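\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\hd}[1]{\par\bigskip\noindent #1\par\nopagebreak\smallskip}
\newcommand{\itm}[2]{\hd{\textbf{(#1)}\ \ #2}}
\newenvironment{stmt}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}
\newcommand{\N}{\mathcal N}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\bP}{\mathbf P}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Hull}{Hull}
\DeclareMathOperator{\nx}{next}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\scp}{sc}
\DeclareMathOperator{\tree}{tree}

\title[Minimal and proper coding by a real]{A Minimal and Proper Forcing for Coding\\ an Arbitrary Universe by a Real}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every model $V$ of ZFC has a class forcing extension $L[r]$, with $r$ a real, which is minimal over $V$, is proper, and has the Sacks property and the $\omega_1$-approximation property. Nothing is assumed about cardinal arithmetic or sharps. If GCH holds, cofinalities are preserved. The construction uses neither fine structure nor the Covering Lemma.
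\end{abstract}

\maketitle

\section*{\S 0. INTRODUCTION}

Jensen's Coding Theorem \cite{BJW} says that a model of ZFC + GCH has a class forcing extension, with the same cofinalities, of the form $L[r]$ for a real $r$. Later work has aimed at simpler proofs and at stronger conclusions. Friedman's proof in \cite{Fsimp} still relies on fine structure. Shelah and Stanley \cite{SS}, and Friedman \cite{Fnofs}, keep fine structure out of the forcing, but they assume that $0^\sharp$ does not exist and they quote the Covering Lemma.

The strengthening closest to this paper is Friedman's Minimal Coding Theorem \cite{Fmin}. It says that if $V=L[A]$ satisfies GCH, then $r$ can also be made minimal over $V$: every set of ordinals in $L[r]$ either lies in $V$ or generates $r$ over $V$. If one only wants an extension of the form $L[r]$, then GCH can be forced first. This is not possible for minimal coding, because the preliminary extension would be an intermediate model.

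We remove GCH from the Minimal Coding Theorem, and we show that the coding real can have the main preservation properties of a Sacks real. The forcing is built from scratch, so we also obtain a proof of Jensen's full theorem that is free of fine structure.

Several ideas are borrowed. Our promises are a form of almost disjoint coding \cite{JS}. From Jensen's proof, as presented in \cite{BJW,Fsimp,Fbook}, come the idea that a limit of conditions should code the collapse of a Skolem hull, the nonstationary support for promises, and the treatment of the critical point of the collapse in (3.2). Fusion is due to Sacks \cite{Sa}, and was combined with coding in \cite{Fmin}. The game between GOOD and BAD is modelled on that of \cite{SS}; compare also the definable closure of \cite{Fit}. The relation recorded in our markers is a version of the stability predicate of \cite{Fst}.

We do not study which large cardinals the forcing preserves. Nor have we determined which of the additional properties below are shared, under GCH, by the forcing of \cite{Fmin}.

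\hd{DISCUSSION.}

In the following theorem, $\Omega$ is a class predicate, which may be empty.

\begin{stmt}{Theorem 1}
Let $(V,\in,\Omega)\models\mathrm{ZFC}$. There is a definable class forcing $\bP$ such that, if $G$ is generic, then $V[G]\models\mathrm{ZFC}$ and $V[G]=L[r]$ for a real $r\notin V$. The classes $V$, $\Omega$, $G$ are definable from $r$ in $L[r]$, and the following hold.
\begin{enumerate}
\item (Minimality and approximation.) If $Z\subseteq V$ and $Z\in L[r]\setminus V$, then there is $a\in V$, countable in $V$, such that $r$ is absolutely definable from $Z\cap a$ and a member of $V$. In particular $Z\cap a\notin V$, and no transitive model of ZF lies strictly between $V$ and $L[r]$.
\item (Sacks property.) For every $f:\omega\to V$ in $L[r]$ there is $g\in V$ with $f(n)\in g(n)$ and $|g(n)|\le 2^{n+1}$ for all $n$.
\item (Properness.) For every $I\in V$, every stationary subset of $[I]^\omega$ in $V$ remains stationary.
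\item (Covering.) Every subset of $V$ which has size at most $\beth_\iota^V$ in $L[r]$ is included in a set which has size $\beth_\iota$ in $V$. Moreover $\aleph_{\iota+1}^{L[r]}=(\beth_\iota^+)^V$ for all $\iota$.
\item If $V\models\mathrm{GCH}$, then cofinalities are preserved, and so is every stationary set of approachable points of a regular cardinal $\kappa$. Hence all stationary subsets of $\kappa$ are preserved, except possibly when $\kappa=\lambda^+$ for a singular $\lambda$ at which $\square_\lambda$ fails.
\end{enumerate}
\end{stmt}

The conclusion $Z\cap a\notin V$ in (1) is the $\omega_1$-approximation property of \cite{Ha}. Under the hypotheses of \cite{SS}, $\square_\lambda$ holds at every singular $\lambda$, so the exception in (5) does not arise. We show in (7.4) that in general some exception is unavoidable, and that the alephs in (4) are the least possible.

Here is an outline. We write $V$ as an increasing union of \emph{levels}. The generic attaches to each level $A$ a \emph{string}, which is a well-ordered sequence of subsets of $A$. Given one entry of a string, the next can be read from the lower strings or, at the bottom, from $r$. There are two obstacles.

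The first is extendability. The strings at all limit levels must be lengthened in step with the strings below them. We take the theory $\tau$ of one large structure and append $\tau\cap A$ at every level $A$ simultaneously. Coherence is then automatic, and no squares or scales are needed.

The second is to recover an entry whose index is a limit. This corresponds to reshaping. The preceding entries will code a collapsed copy of a run of a game. The required entry is written in this copy, in pieces which GOOD has left at higher and higher levels. The decoder can tell her pieces from imitations by BAD, because she writes at consecutive $\Sigma_k$-correct levels. This leads to the main lemma, whose game is defined in (4.1).

\begin{stmt}{Lemma 2}
For each $k\ge2$, GOOD has a winning strategy in the closure game in which every move of BAD must belong to the next $\Sigma_k$-correct level.
\end{stmt}

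By reflection, the restriction does not prevent BAD from meeting definable dense classes. Finally, the strings in a condition are allowed to depend on the generic real. Conditions can therefore be glued along disjoint open sets of reals, and this gives minimality.

\hd{SUMMARY AND ORGANIZATION.}

In \S1 we set up the coding apparatus and prove that decoding is unique and absolute. The conditions are defined in \S2, and \S3 gives the ways of extending them. Lemma 2 is proved in \S4; the central step is (4.4). In \S5 we derive the fusion lemmas and pretameness. In \S6 we show that the extension is $L[r]$, and in \S7 we complete the proof of Theorem 1.

\hd{NOTATION AND TERMINOLOGY.}

We treat $V$ as a countable transitive model. Classes are definable over $(V,\in,\Omega)$ with parameters. As in \cite{SS}, the larger of two conditions is the stronger. ZFC$^-$ is ZFC without Power Set, formulated with Collection and the well-ordering principle. \emph{Absolute} means absolute between transitive models of ZFC$^-$. An absolute property is $\Sigma_1$ over $V$.

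The letter $x$ ranges over $2^\omega$, and $t$ ranges over $2^{<\omega}$. For a perfect tree $T\subseteq 2^{<\omega}$, $[T]$ is its set of branches, its \emph{stem} is its least splitting node, and $T_t$ is the set of its nodes comparable with $t$.

The \emph{true levels} are defined in $V$ by
\[
H_0=H(\omega),\qquad H_{\iota+1}=H(|H_\iota|^+),\qquad H_\iota=\bigcup_{\gamma<\iota}H_\gamma\ \text{ for limit }\iota .
\]
Thus $|H_\iota|=\beth_\iota$, every subset of $H_\iota$ belongs to $H_{\iota+1}$, and $(H_\iota,\in)\prec_{\Sigma_1}(V,\in)$ for $\iota>0$.

We write $B\prec_nA$ for $(B,\in,\Omega\cap B)\prec_{\Sigma_n}(A,\in,\Omega\cap A)$. For each standard $n$, $C_n$ is the closed unbounded class of true levels $A\prec_nV$. All true levels belong to $C_0$, and for $n\ge2$ the members of $C_n$ have limit index. For a true level $A$ let
\[
R(A)=\{(n,B):n>0,\ B\subsetneq A\text{ is a true level},\ B\prec_nA\}\cup\{(0,w):w\in\Omega\cap A\}.
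\]

\section*{\S 1. THE CODING APPARATUS}

In (1.1)--(1.5) we work in ZFC$^-$ with a fixed real $x$.

\itm{1.1}{CHAINS, STRINGS AND PATTERNS.}

A \emph{chain} is a nonempty set $K$, well-ordered by inclusion and closed under unions of nonempty bounded subsets, whose members are transitive sets that include $H_0$ and are closed under pairing. Its members are its \emph{levels}. We write $A<B$ for proper inclusion and $A^+$ for the next level, and we speak of successor and limit levels. The least level is neither.

A \emph{string on $A$} is a nonempty well-ordered sequence of distinct subsets of $A$, called its \emph{entries}. We identify it with the reflexive well-ordering of its entries. A \emph{limit entry} is one whose index is a limit ordinal.

A \emph{pattern} is a set $s$ of triples $(u,v,t)$. Its \emph{value} at $x$ is
\[
s[x]=\{(u,v):(u,v,t)\in s\text{ for some }t\subset x\}.
\]
The value of a union of patterns is the union of their values. A sequence of patterns is evaluated term by term. To \emph{append} $y$ to $s$ is to add $(y,y,\emptyset)$ and all $(u,y,t)$ such that $(u,u,t)\in s$.

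\itm{1.2}{THEORIES.}

A \emph{structure} has the form $\N=(N,\in,\lhd,q,a)$, where $N\supseteq H_0$ is transitive and closed under pairing, $\lhd$ well-orders $N$, and $q,a\in N$ are constants. Identifying formulas with integers, put
\[
\Th(\N)=\{(\varphi,w):w\in N,\ \N\models\varphi(w)\}.
\]
If $A\subseteq N$ is a level of some chain, $\Hull^\N(A)$ is the elementary substructure of elements definable from a parameter in $A$. Tarski's argument gives:
\begin{equation}\tag{T}
\text{no }w\in\Hull^\N(A)\text{ satisfies }w\cap A=\Th(\N)\cap A.
\end{equation}
Indeed, suppose that $w$ is defined from $b\in A$. Choose $\psi$ so that, for all $n$, $\psi((n,b))$ holds iff $(n,(n,b))\notin w$. Then $w$ and $\Th(\N)$ disagree about $(\psi,(\psi,b))$.

We call $y$ a \emph{theory on $A$} if $y=\Th(\N)\cap A$ for a structure with $A\subseteq N=\Hull^\N(A)$ whose constant $q$ has the form $\langle(q_B,z_B):B\in K\rangle$, where $K$ is a chain containing $A$ and the $q_B$ are patterns. Such an $\N$ is the transitive collapse of the term model of $y$. So it is unique, and both its existence and its value are absolute.

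The \emph{history} of $y$ is $q_A$. If $A$ has a successor $B$ in $K$, then $B$ is the \emph{scope} $\scp(y)$ of $y$, and $q_B$ is the \emph{table} of $y$. We say that $y$ \emph{answers $u$ with $w$} if the value of its table at $x$ is a linear ordering in which $w$ immediately follows $u\cap\scp(y)$. A set which is not a theory, or has no table, answers nothing.

Note that $\emptyset$, singletons, and $A$ itself are not theories on $A$. If $A$ is a true level, the scope of any theory on $A$ in $V$ is included in the next true level, since $|N|\le|A|$.

\itm{1.3}{TOWERS, MARKERS AND SEALS.}

A \emph{tower} is a sequence $P=\langle P_A:A\in K\rangle$, where $K$ is a chain and $P_A$ is a string on $A$. A \emph{marker} is a singleton $\{(R,k,Y)\}$ with $k<\omega$. If the second entry of $P_{A^+}$ is a marker, we call it the marker \emph{of $A$}.

Let $K_0$ be a nonempty initial segment of $K$ with no largest member, and let $\Lambda=\bigcup K_0$. Suppose that each $A\in K_0$ has a marker $\{(R_A,k_A,Y_A)\}$. Define
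\[
K_{n+1}=\{B\in K_n:(n+1,B)\in R_A\text{ for all }A\in K_n\text{ with }A>B\}.
\]
Since the $K_n$ decrease, there is at most one $k$ such that $K_k$ is cofinal in $K_0$ and $k_A=k$ for all sufficiently large $A\in K_k$. If there is one, the \emph{seal} of $P$ at $\Lambda$ is the set of those $w$ which belong to $Y_A$ for all sufficiently large $A\in K_k$. The seal depends only on the markers of a final segment of $K_0$.

\itm{1.4}{READING AND CERTIFICATION.}

Let $\Lambda$ be a level of $K$ other than the least, or let $\Lambda=\bigcup K$ if $K$ has no largest member. We define a partial function $\nx_\Lambda$ from the part of $P$ below $\Lambda$.

If $\Lambda=A^+$, then $\nx_\Lambda(u)$ is defined iff cofinally many entries of $P_A$ answer $u$. It is the set of those $w$ which belong to the answers to $u$ of cofinally many entries.

Otherwise $\nx_\Lambda(u)$ is the unique $v\subseteq\Lambda$, if there is one, such that $v\cap B$ immediately follows $u\cap B$ in $P_B$ for all sufficiently large $B<\Lambda$.

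The string $P_\Lambda$ is \emph{read from below} if $P_\Lambda(\eta+1)=\nx_\Lambda(P_\Lambda(\eta))$ for every index $\eta+1$, and $P_\Lambda(0)$ is $\emptyset$ for successor $\Lambda$ and the seal at $\Lambda$ for limit $\Lambda$. A pair $(P,X)$ is \emph{complete} if:
\begin{itemize}
\item[(a)] $K$ has no largest member, each $P_A$ has limit length, and each $A^+$ is the union of the scopes of the entries of $P_A$;
\item[(b)] $P_A$ is read from below for every $A\ne\min K$;
\item[(c)] $X$ is the seal at $\bigcup K$, and $\nx_\Lambda(X\cap\Lambda)$ is undefined for every $\Lambda\in K\cup\{\bigcup K\}$ other than $\min K$.
\end{itemize}
The \emph{bottom} of the pair is $(\min K,P_{\min K})$. The pair \emph{justifies} an entry $y$ of a string on $A$ if $y=X\cap A$ and its bottom consists of $A$ and the part of the string before $y$.

By induction, a complete pair is \emph{certified} if every limit entry of every one of its strings is justified by a certified pair. Its \emph{depth} is its rank in this induction. If $(P,X)$ is certified and $\Lambda\in K$, then the pair $(P{\restriction}[\Lambda,\infty),X)$, obtained by deleting the levels below $\Lambda$, is certified and has no greater depth.

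\begin{stmt}{(1.5) Lemma}
\begin{enumerate}
\item Two certified pairs with the same bottom are equal.
\item If an inner model $N$ of ZFC$^-$ contains $x$ and the bottom of a certified pair, then the pair belongs to $N$ and is certified in $N$.
\end{enumerate}
\end{stmt}

\begin{proof}
(1) Let the pairs be $(P,X)$ and $(Q,Y)$. We use induction on the natural sum of their depths, and compare them level by level.

Suppose that they agree so far. If there is a last level so far, (a) gives both the same next level. Otherwise let $\Lambda$ be the union of the levels so far. If $P$ ends here and $Q$ does not, then $Q_\Lambda(0)=X$ and $Q_\Lambda(1)=\nx_\Lambda(X)$, contrary to (c) for $P$. By symmetry, either both end, and then $X=Y$, or both have the level $\Lambda$.

At a common new level $\Lambda$, compare the strings index by index. The first entry and the successor steps agree by (a) and (b). At a limit index of both strings, the entries agree by the induction hypothesis for the justifying pairs. Suppose finally that $P_\Lambda=Q_\Lambda{\restriction}\eta$ and $\eta$ is an index of $Q_\Lambda$. By the induction hypothesis, the pair justifying $Q_\Lambda(\eta)$ is $(P{\restriction}[\Lambda,\infty),X)$. So $Q_\Lambda(\eta)=X\cap\Lambda$, and $Q_\Lambda(\eta+1)=\nx_\Lambda(X\cap\Lambda)$. This again contradicts (c).

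(2) We use induction on the depth of the pair $(P,X)$. Starting from its bottom, run the following procedure in $N$.

After a level $A$ comes the union of the scopes of the entries at $A$. After a sequence of levels with no last member comes its union $\Lambda$, unless $\nx_\Lambda$ is undefined on the seal at $\Lambda$, in which case we halt. The string at a new level $\Lambda$ starts with $\emptyset$ or the seal, and continues by $\nx_\Lambda$. At a limit index we look for a pair $(Q,Y)$, certified in $N$, whose bottom consists of $\Lambda$ and the string so far. If there is one and $\nx_\Lambda(Y\cap\Lambda)$ is defined, the entry is $Y\cap\Lambda$. Otherwise the string ends.

A pair certified in $N$ is certified, so by (1) there is at most one candidate $(Q,Y)$. At a limit entry of $P$, the induction hypothesis supplies it. At the end of $P_\Lambda$, the only possible candidate is $(P{\restriction}[\Lambda,\infty),X)$, so the string ends by (c). Thus the procedure reproduces $P$, and with it the seal $X$. The pairs justifying the limit entries of $P$ are certified in $N$, and hence so is $(P,X)$.
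\end{proof}

\itm{1.6}{``ALWAYS'', TRANSFER AND CERTIFICATES.}

We now let $x$ vary. A statement $\varphi(a,x)$ is \emph{simple} if it is a conjunction of assertions ``$s[x]$ is well-founded'' and of a formula of infinitary propositional logic in the atoms ``$t\subset x$'', where the patterns $s$ and the formula are absolute functions of $a$.

Apart from certification, the notions of (1.1)--(1.4) give simple statements when applied to the values of given patterns. Their quantifiers range over integers, levels and possible entries, and histories, scopes and tables do not depend on $x$. Well-foundedness is used only to assert that a value is a string. Words such as ``first'' and ``limit entry'' are read order-theoretically.

A simple statement holds \emph{always on $t$} if the collapse which makes its patterns and formula countable forces it for all $x\supset t$. \emph{Always} means always on $\emptyset$.

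This notion is absolute, and it implies the statement for every $x\supset t$ in every larger transitive model of ZFC$^-$. To see this, let $N\subseteq N'$ be two such models and let $g$ be generic over $N'$ for the collapse. In $N[g]$ the assertion about all $x\supset t$ is $\Pi^1_1$, so it has the same truth value in $N'[g]$. In proving that something holds always, we may therefore fix an $x$ in a generic extension and use at $x$ everything already known to hold always.

We shall use the following principle, which we call \emph{transfer}. Let $(M,\in)\prec_{\Sigma_1}(V,\in)$, let $\pi$ be its transitive collapse, and let $a\in M$. Then every $\Sigma_1$ property of $a$ holds of $\pi(a)$ in the collapsed model, and hence in $V$. This applies to ``always'' statements. It also shows that absolute functions commute with $\pi$.

By induction, $(c,X)$ is a \emph{certificate} if $c=\langle c_A:A\in K\rangle$ is a sequence of patterns and there is a set $W$ of certificates such that, always, $(c[x],X)$ is complete and each of its limit entries is justified by $(w[x],Y)$ for some $(w,Y)\in W$. In that case $(c[x],X)$ is certified in every larger model, for every $x$ in that model.

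A pattern $s$ for a string on $A$ is \emph{justified} if there is a set $W$ of certificates such that, always, each limit entry of $s[x]$ is justified in this way by a member of $W$. Both notions are $\Sigma_1$, since they are witnessed by a well-ordered list of certificates.

\section*{\S 2. THE CONDITIONS: DEFINITIONS}

From now on levels are true levels, unless they belong to a collapsed structure. A condition will consist of a tree and a system. We work in $V$.

\itm{2.1}{SYSTEMS.}

A \emph{system} is a sequence $p=\langle(p_A,z^p_A):A\le\tp(p)\rangle$, indexed by the levels up to some level $\tp(p)$, with the following properties.
\begin{itemize}
\item[(A)] $p_A\in A^+$ is a pattern, and $p_A[x]$ is always a string on $A$ with a last entry. If $A$ is not a limit level, the first entry is always $\emptyset$. If $A=B^+$, there is always a second entry, which is a marker with first coordinate $R(B)$.
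\item[(B)] Let $A$ be a limit level.
\begin{itemize}
\item[(1)] The first entry of $p_A[x]$ is always the seal at $A$ of $\langle p_B[x]:B<A\rangle$.
\item[(2)] For each $(v,v,t)\in p_A$ there is $A'<A$ such that the following holds always on $t$, for all $B\in(A',A)$. The set $v\cap B$ is an entry of $p_B[x]$, and if $v$ immediately follows $u$ in $p_A[x]$, then $v\cap B$ immediately follows $u\cap B$ in $p_B[x]$.
\item[(3)] There is $A'<A$ such that always, for all $B\in(A',A)$, if $v$ is the last entry of $p_A[x]$, then $v\cap B$ is the last entry of $p_B[x]$.
\end{itemize}
\item[(C)] Each $p_A$ is justified.
\item[(D)] Always, if an entry $y$ of $p_A[x]$ is a theory on $A$ with history $h$, then the part of $p_A[x]$ before $y$ is $h[x]$.
\item[(E)] $z^p_A$ is a set of at most $|A|$ subsets of $A^+$. For each inaccessible $\rho$, the set of $\iota<\rho$ for which $z^p_{H_\iota}$ is defined and nonempty is nonstationary in $\rho$.
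\end{itemize}

A system $q$ \emph{lengthens $p$ on $t$} if $\tp(p)\le\tp(q)$ and, always on $t$, each $p_A[x]$ is an initial segment of $q_A[x]$. Such a $q$ \emph{keeps the promises of $p$ on $t$} if the following holds always on $t$:
\begin{quote}
if $A<\tp(p)$, $u,v\in z^p_A$, and $v$ immediately follows $u$ in $p_{A^+}[x]$, then every entry $y$ of $q_A[x]$ beyond $p_A[x]$ which answers $u$ does so with $v\cap\scp(y)$.
\end{quote}
We write $p\le^tq$ if both of these hold and $z^p_A\subseteq z^q_A$ for all $A\le\tp(p)$. This relation is transitive. We write $p\le q$ for $p\le^\emptyset q$. For a level $J$, we write $p\le_Jq$ if $p\le q$ and the two systems are identical below $J$.

\itm{2.2}{CODING THE BOTTOM STRING.}

Fix a recursive list $\langle i_l:l<\omega\rangle$ of $H_0$ in which each member occurs infinitely often. If $S$ is a perfect tree and $x\in[S]$, let $x^S\in2^\omega$ record the directions taken by $x$ at the splitting nodes of $S$. For $y\subseteq H_0$ and $m<\omega$, let $S[y,m]$ be the perfect tree whose branches are the $x\in[S]$ such that
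\[
x^S(2l)=1\iff i_l\in y\qquad\text{for all }l\ge m .
\]
Given $S$ and $x$, there is at most one $y$ such that $x$ is a branch of some $S[y,m]$.

Suppose that $y\subseteq H_0$ and that, for each $i\in H_0$, the set $\{w:(i,w)\in y\}$ is a theory on $H_0$ whose structure has as its constant $a$ a triple with first coordinate $m_i$. Then we put $\tree(y)=\bigcap_im_i$.

The real $x$ \emph{follows} a string $s$ on $H_0$ if the next clauses define, for every index $\eta$ of $s$, a perfect tree $S_\eta$ with $x\in[S_\eta]$:
\begin{itemize}
\item $S_0=2^{<\omega}$;
\item $S_{\eta+1}=S_\eta[s(\eta+1),m]$, where $m$ is least such that $x$ is a branch of this tree;
\item $S_\eta=\tree(s(\eta))$ for limit $\eta$.
\end{itemize}
If $\eta$ is the last index, $S_\eta$ is the \emph{final tree}.

\begin{stmt}{(2.3) Definition}
A condition of $\bP$ is a pair $(T,p)$ such that $p$ is a system and, for some perfect tree $S$ and some $t\in S$, we have $T=S_t$ and every $x\in[T]$ follows $p_{H_0}[x]$ with final tree $S$.

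We put $(T,p)\le(U,q)$ iff $U\subseteq T$ and $p\le^tq$, where $t$ is the stem of $U$.
\end{stmt}

The requirement on $[T]$ is $\Pi^1_1$ in hereditarily countable parameters, so it persists to larger models. The weakest condition has the full tree, top $H_0$, the constant string $\langle\emptyset\rangle$, and no promises. If $(T,p)$ is a condition and $t\in T$, then $(T_t,p)$ is a stronger condition, which we call a \emph{restriction} of it.

\section*{\S 3. THE CONDITIONS: BASIC LEMMAS}

\itm{3.1}{PADDING, GLUING AND MIXING.}

To \emph{pad} $p$ up to a higher level, give each new level $B^+$ the constant string $\langle\emptyset,\{(R(B),0,B)\},B^+\rangle$, give each new limit level $A$ the constant string $\langle A\rangle$, and make no new promises. The seal at a new limit level $A$ is $A$, with $k=0$. So (B) holds, and the other clauses are immediate. The result is a system extending $p$ and identical to it on the old levels.

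Let $t_0,\dots,t_n$ be a maximal antichain in $2^{<\omega}$, and let $q^0,\dots,q^n$ be systems. To \emph{glue} them, pad them to the largest of their tops and put
\[
q_A=\{(u,v,t\cup t_i):i\le n,\ (u,v,t)\in q^i_A,\ t\text{ is comparable with }t_i\},\qquad z^q_A=\bigcup_iz^{q^i}_A .
\]
Then $q_A[x]=q^i_A[x]$ for $x\supset t_i$. Hence $q$ is a system; in (B)(3) we take the largest of finitely many bounds. We have $q^i\le^{t_i}q$. If $p\le^{t_i}q^i$ for all $i$, then $p\le q$.

Let $p\le q$, and let $J\le\tp(p)$ be a successor level. To \emph{mix} at $J$ is to take the components of $p$ below $J$ and those of $q$ from $J$ on. Since (B) concerns only final segments of the levels below a limit, the result $q'$ is a system. Also $p\le_Jq'$, since $q'$ has no new entries below $J$.

\begin{stmt}{(3.2) Lemma}
Let $(M,\in)\prec_{\Sigma_1}(V,\in)$, with collapse $\pi$. Let $p\in M$ be a system, and let $A\le\tp(p)$ be a level with $A\subseteq M$. Let $A^*$ be the least level in $M$ with $A^*\ge A$. Then $\pi(A^*)=A$, and always $\pi(p_{A^*})[x]=p_A[x]$. If $A^*\ne A$, then $z^p_A=\emptyset$.
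\end{stmt}

\begin{proof}
Suppose first that $A\in M$. For $w\in M\cap A^+$, $M$ contains a map of $A$ onto the transitive closure of $\{w\}$. So $\pi$ is the identity on $M\cap A^+$, and the lemma follows.

Now let $A\notin M$. The levels below $A$ are members of $A$, hence of $M$. The sequence of levels of $p$ is also in $M$. So $A$ and $A^*$ are limit levels. If $w\in M\cap A^*$, the least level containing $w$ is in $M$ and below $A^*$, hence below $A$. Thus $M\cap A^*=A$ and $\pi(A^*)=A$. Moreover $\pi$ sends $\langle p_B:B<A^*\rangle$ to $\langle p_B:B<A\rangle$.

By transfer, $\pi(p_{A^*})[x]$ is always a string on $A$ with a last entry, and $\pi(p_{A^*})$ satisfies (B) and (C) over $\langle p_B:B<A\rangle$. The same is true of $p_A$. These requirements determine the string. Its first entry is given by (B)(1), its successor entries by (B)(2), and its limit entries by (C) and (1.5). By (B)(2) and (B)(3), an entry is last iff $\nx_A$ is undefined on it. So the two values agree.

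Write $A=H_\iota$ and $A^*=H_\rho$, so that $M\cap\rho=\iota<\rho$. If some $H_\gamma$ with $\gamma<\rho$ could be mapped cofinally into $\rho$, then $M$ would contain such a $\gamma$ and such a map, and the range would be included in $\iota$. Hence $\rho$ is inaccessible. Now $M$ contains a club of $\rho$ witnessing (E), and this club contains $\iota$. So $z^p_A=\emptyset$.
\end{proof}

\itm{3.3}{APPENDING A THEORY.}

Let $q$ be a system, and let $\N=(\Theta,\in,\lhd,q,a)$ be a structure whose universe is a level. Let $J\le\tp(q)$ be a level which is not a limit, and put $\tau=\Th(\N)$. We define $q^*=q^*(\N,J)$ by changing $q$ as follows, for $J\le A\le\tp(q)$. Append $\tau\cap A$ to $q_A$. If $A\in\Hull^\N(A)$, also replace $z^q_A$ by $\Hull^\N(A)\cap\mathcal P(A^+)$.

\begin{stmt}{Lemma}
$q^*$ is a system and $q\le_Jq^*$. For $J\le A\le\tp(q)$, the set $y=\tau\cap A$ has the following properties.
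\begin{enumerate}
\item It is a theory on $A$. Always, its history has the value $q_A[x]$, and $y$ is not an entry of $q_A[x]$.
\item If $A\in\Hull^\N(A)$ and $A<\tp(q)$, then $\scp(y)=\Hull^\N(A)\cap A^+$. Always, if $u,v\in\Hull^\N(A)$ and $v$ immediately follows $u$ in $q_{A^+}[x]$, then $y$ answers $u$ with $v\cap\scp(y)$.
\end{enumerate}
\end{stmt}

\begin{proof}
Apply (3.2) to $M=\Hull^\N(A)$. The collapsed structure witnesses that $y$ is a theory on $A$, with history $\pi(q_{A^*})$. The entries of $q_A[x]$ therefore belong to the collapsed structure, while $y$ does not, by (T). This proves (1).

In (2), $\pi$ is the identity on $M\cap A^+$. So $\scp(y)=\pi(A^+)=M\cap A^+$, and $\pi(u)=u\cap\scp(y)$ for $u\in M$ with $u\subseteq A^+$. The value of the table $\pi(q_{A^+})$ is the image under $\pi$ of the ordering $q_{A^+}[x]$ restricted to $M$. This gives (2).

Clauses (A) and (D) for $q^*$ follow from (1). Clause (C) holds because no limit entry was added. At a limit level above $J$, clauses (B)(2) and (B)(3) for the new entry follow from (B)(3) for $q$, and the rest of (B) is inherited. For (E), let $\rho$ be inaccessible with $H_\rho\le\tp(q)$. For club many $\iota<\rho$ we have $\Hull^\N(H_\iota)\cap H_\rho=H_\iota$, and no promise is added at these levels.

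Finally, if $A\in\Hull^\N(A)$, then $z^q_A\subseteq\Hull^\N(A)$, and the promises at $A$ are kept by (2). Otherwise $z^q_A=\emptyset$ by (3.2).
\end{proof}

\begin{stmt}{(3.4) Lemma}
Let $(T,q)$ be a condition and let $q\le q'$. Suppose that, for a fixed $y$, $q'_{H_0}[x]$ is always $q_{H_0}[x]$ followed by $y$. Then $(T',q')$ is a condition extending $(T,q)$, for some $T'$.
\end{stmt}

\begin{proof}
Let $T=S_t$ as in (2.3), and let $m$ be the length of $t$. Then $S[y,m]$ has a branch $x_0\supset t$. Let $m'\le m$ be least with $x_0\in[S[y,m']]$. Choose $t'$ with $t\subseteq t'\subset x_0$, long enough to determine $x_0^S{\restriction}2m$, and put $T'=S[y,m']_{t'}$. The least number is $m'$ for every branch of $T'$, so each branch follows the new string with final tree $S[y,m']$.
\end{proof}

\section*{\S 4. STRATEGIC CLOSURE}

\itm{4.1}{THE GAME.}

Fix $k\ge2$, a system $p^0$, and a level $J\le\tp(p^0)$ which is not a limit. Put $\Theta_0=\tp(p^0)$ and $\delta=|\Theta_0|$. For $\xi<\delta$, let $\Theta_{\xi+1}$ be the least member of $C_k$ above $\Theta_\xi$, and take unions at limits. Let $J_\xi$ be the least level $\ge J$ of size greater than $\xi$. It is not a limit level, and $J_\xi\le\Theta_0$.

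In round $\xi<\delta$, BAD plays a system $q^\xi\in\Theta_{\xi+1}$ with $p^\xi\le_{J_\xi}q^\xi$, together with a set $m_\xi\subseteq2^{<\omega}$. GOOD replies with $p^{\xi+1}$, where $q^\xi\le_{J_\xi}p^{\xi+1}$. At a limit $j\le\delta$, GOOD must play $p^j$ with $q^\xi\le_{J_\xi}p^j$ for all $\xi<j$. Each move $p^\xi$ of GOOD must have top $\Theta_\xi^+$. She wins if she can always move.

Since $\Theta_{\xi+1}$ is a limit level, $p^\xi\in\Theta_{\xi+1}$. The sets $m_\xi$ matter only in (5.1); elsewhere we take them to be empty.

\itm{4.2}{THE STRATEGY.}

Fix a well-ordering $\lhd$ of $\Theta_\delta$. Fix also a bijection $e:\delta\to\Theta_0$ which maps $|A|$ onto $A$ for every level $A\le\Theta_0$. As the game proceeds, define
\begin{gather*}
\N_\xi=\bigl(\Theta_{\xi+1},\in,\lhd,q^\xi,(m_\xi,e,\langle\N_\zeta:\zeta<\xi\rangle)\bigr),\qquad\tau_\xi=\Th(\N_\xi),\\
X_\xi=\{(e(\zeta),w):\zeta<\xi,\ w\in\tau_\zeta\}\subseteq\Theta_\xi .
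\end{gather*}
In each of her moves $p^\xi$, GOOD gives the top level $\Theta_\xi^+$ the constant string
\[
\langle\emptyset,\{(R(\Theta_\xi),k,X_\xi)\}\rangle
\]
and no promises. The rest of $p^{\xi+1}$ is obtained by forming $(q^\xi)^*(\N_\xi,J_\xi)$ and padding it up to $\Theta_{\xi+1}$. This is legal by (3.1) and (3.3).

Let $j\le\delta$ be a limit. Call a level $A<\Theta_j$ \emph{active} if $J\le A$ and $j\le|A|$; equivalently, if $J_\xi\le A$ for all $\xi<j$. GOOD defines the rest of $p^j$ as follows.
\begin{itemize}
\item At an inactive level $A<\Theta_j$, the components of the $q^\xi$ are eventually constant, and she keeps the eventual value.
\item At an active level $A$, she appends $X_j\cap A$ to $s_A=\bigcup_\xi q^\xi_A$, and she takes the union of the sets $z_A^{q^\xi}$.
\item At the level $\Theta_j$, she puts the constant string $\langle X_j\rangle$ and no promises.
\end{itemize}
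Assuming that the play before $j$ is legal, we show in (4.3)--(4.5) that this move is legal.

\begin{stmt}{(4.3) Lemma}
Let $K_0$ be a set of levels, with no largest member, in which $K_0\cap C_k$ is cofinal. Define the $K_n$ by the recursion of (1.3), with $R_A=R(A)$. Then $K_n=K_0\cap C_n$ for $n\le k$.
\end{stmt}

\begin{proof}
Assume this for some $n<k$. If $B\in C_{n+1}$ and $B<A\in C_n$, then $B\prec_{n+1}A$. So $K_0\cap C_{n+1}\subseteq K_{n+1}$. Conversely, given $B\in K_{n+1}$, take $A\in K_0\cap C_k$ above $B$. Then $B\prec_{n+1}A\prec_{n+1}V$.
\end{proof}

\begin{stmt}{(4.4) Lemma}
Let $A$ be active. There is a certificate $(c,\bar X)$ with least level $A$ such that $\bar X\cap A=X_j\cap A$ and, always, $c_A[x]=s_A[x]$. Always, $X_j\cap A$ is not an entry of $s_A[x]$.
\end{stmt}

\begin{proof}
For those $\xi<j$ with $A<\tp(q^\xi)$, let $M_\xi=\Hull^{\N_\xi}(A)$. Since $e$ maps $j$ into $A$, we have $j\subseteq M_\zeta$, and so $\N_\xi\in M_\zeta$ whenever $\xi<\zeta$. Hence the $M_\xi$ increase. Their union $M$ is $\Sigma_1$-elementary in $(V,\in)$, and it contains $q^\xi$, $\tau_\xi$, $X_\xi$ and $\Theta_\xi$ for $\xi<j$. If $B\in M$ is a level, then $R(B)\in M$, since it can be read from a marker of some $q^\xi$.

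Let $\pi:M\to\bar M$ be the collapse. For levels $B\in M$ with $B\ge A$, put
\[
c_{\pi(B)}=\bigcup_\xi\pi(q^\xi_B),\qquad\text{and let}\quad\bar X=\bigcup_{\xi<j}\pi(X_\xi).
\]
These $\pi(B)$ form a chain $K$ with no largest member. By (3.2), its least member is $A$, and always $c_A[x]=s_A[x]$. Since $\pi$ is the identity on $A$, we have $\pi(w)\cap A=w\cap A$ for all $w\in M$. In particular $\bar X\cap A=X_j\cap A$. We claim that
\begin{equation}\tag{$\dagger$}
\text{no }w\in\bar M\text{ satisfies }w\cap A=\bar X\cap A .
\end{equation}
Otherwise some $M_\xi$ contains a $w$ with $w\cap A=X_j\cap A$. Then $\{v:(e(\xi),v)\in w\}$ belongs to $M_\xi$ and agrees with $\tau_\xi$ on $A$, contrary to (T). All entries of $c[x]$ belong to $\bar M$, so $(\dagger)$ gives the last assertion of the lemma.

By transfer, each $\pi(q^\xi)$ satisfies (B), (C) and the ``always'' clauses of (A), with $\pi(R(B))$ in place of $R(B)$. Also, for $\xi<\zeta$, $\pi(q^\zeta)$ lengthens $\pi(q^\xi)$ and keeps its promises. Fix $x$ in a generic extension. Each string of $c[x]$ is the union of its initial segments $\pi(q_B^\xi)[x]$. So the sets of certificates given by (C) for the $\pi(q^\xi)$, taken together, justify all limit entries of $c[x]$. It remains to check that $(c[x],\bar X)$ is complete.

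\smallskip
(a) Let $B\in M$ be a level with $B\ge A$. For large $\xi$, we have $B\in M_\xi\subseteq\Hull^{\N_\xi}(B)$ and $J_\xi\le B<\tp(q^\xi)$. By (3.3), $y_\xi=\tau_\xi\cap B$ is then always an entry of $q^{\xi+1}_B[x]$ beyond $q^\xi_B[x]$, and its scope includes $M_\xi\cap B^+$.

By transfer, the $\pi(y_\xi)$ are cofinal in $c_{\pi(B)}[x]$, and this string has limit length. Each member of $\pi(B^+)$ lies in the scope of $\pi(y_\xi)$ for all large $\xi$. The scope of any entry is included in $\pi(B^+)$, by the last remark of (1.2) and transfer.

\smallskip
(b) At limit levels this follows from (B)(1) and (B)(2) for the $\pi(q^\xi)$. At a successor level $\pi(B^+)$, the first entry is $\emptyset$. Suppose that $\pi(v)$ immediately follows $\pi(u)$ there. For large $\xi$, this already holds in $\pi(q^\xi_{B^+})[x]$, and $B,u,v\in M_\xi$.

For such $\xi$, GOOD put $u$ and $v$ among the promises at $B$, so they are among those of $q^{\xi+1}$. Hence every sufficiently late entry $y$ of $c_{\pi(B)}[x]$ which answers $\pi(u)$ does so with $\pi(v)\cap\scp(y)$. By (3.3)(2) and transfer, $\pi(y_\xi)$ does answer $\pi(u)$ for all large $\xi$. By what was said about scopes in (a), $\nx_{\pi(B^+)}(\pi(u))=\pi(v)$.

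\smallskip
(c) Apply (4.3) to the set of levels $B\ge A$ in $M$. The map $\pi$ carries the recursion for this set to the recursion which defines the seal of $c[x]$ at $\bigcup K$. So a final segment of $K_k$ consists of the $\pi(\Theta_\xi)$, for large $\xi<j$. Their markers are $\{(\pi(R(\Theta_\xi)),k,\pi(X_\xi))\}$, and therefore the seal is $\bar X$.

Suppose that $\nx_\Lambda(\bar X\cap\Lambda)$ were defined for some $\Lambda>A$. If $\Lambda$ is a limit level or is $\bigcup K$, then $\bar X\cap B$ is an entry of $c_B[x]$ for some $B\in K$. If $\Lambda$ is a successor level, then $\bar X\cap\Lambda\cap\scp(y)$ occurs in the table of some entry $y$, and this table belongs to $\bar M$. Either way, some member of $\bar M$ agrees with $\bar X$ on $A$, contrary to $(\dagger)$.
\end{proof}

\itm{4.5}{PROOF OF LEMMA 2.}

We check that $p^j$ is a system. At an active level, $s_A\in A^+$ because $j\le|A|$. By (4.4), $X_j\cap A$ is a new limit entry and is justified. This gives (A) and (C). A theory has members of the form $(\varphi,\emptyset)$, and $X_j$ has none. So the entries added at stage $j$ are not theories. Hence (D) holds, and the promises of every $q^\xi$ are kept.

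For (B), note that the last entry of $p^j_B[x]$ is $X_j\cap B$ whenever $J\le B<\Theta_j$. This is clear if $B$ is active. Otherwise $i=|B|<j$. Then $B$ was active at the limit stage $i$ and has not been changed since, and $X_i\cap B=X_j\cap B$ by the choice of $e$. This observation gives (B)(3) at the active limit levels and at $\Theta_j$. It also gives (B)(2) for the new entries, which have no immediate predecessor. By (4.3), the seal at $\Theta_j$ is $\bigcup_{\xi<j}X_\xi=X_j$. Every other instance of (B) is inherited from some $q^\xi$.

The size requirement in (E) is clear. If $p^j$ has promises at $H_\iota$, then so does some $q^\xi$ with $\xi<\beth_\iota$. Below an inaccessible, $\beth_\iota=\iota$ on a club, so the rest of (E) follows by taking a diagonal union. Thus $p^j$ is a legal move. \qed

\begin{stmt}{(4.6) Remark}
Let $J=H_0$. The bottom string of $p^{n+1}$ is that of $q^n$ followed by $\tau_n\cap H_0$. The bottom string of $p^\omega$ is the union of the earlier ones followed by $y=X_\omega\cap H_0$, and $\tree(y)=\bigcap_nm_n$.
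\end{stmt}

\section*{\S 5. FUSION AND PRETAMENESS}

In each of the next three proofs, GOOD follows her strategy and BAD chooses witnesses to a fixed formula. We first pad the given system so that its top contains the parameters, including the index set $I$. We then choose $k$ so large that, whenever a witness exists for arguments in some $\Theta\in C_k$, there is one in $\Theta$. BAD takes the $\lhd$-least witness in $\Theta_{\xi+1}$. Since $\Theta_{\xi+1}$ is a limit level, restricting, gluing and mixing do not lead out of it.

\begin{stmt}{(5.1) Lemma}
Let $\bp\in\bP$. Let $\langle E_a:a\in I\rangle$ be a definable family of classes of pairs of conditions, each closed under strengthening the coordinates. Suppose that every extension of $\bp$ has a pair of extensions in each $E_a$.

Then there is a function in $V$ which assigns to each $\langle a_0,\dots,a_{n-1}\rangle\in I^n$ conditions $\bp_\sigma$ $(\sigma\in2^n)$, with $\bp_\emptyset=\bp$, such that the following hold along any $\langle a_n:n<\omega\rangle\in I^\omega$.
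\begin{enumerate}
\item For $\sigma\in2^n$, $(\bp_{\sigma0},\bp_{\sigma1})\in E_{a_n}$. The stems of these two conditions are incomparable and extend the stem of $\bp_\sigma$.
\item There is $\bq\ge\bp$ above which every set $\{\bp_\sigma:\sigma\in2^n\}$ is predense.
\end{enumerate}
\end{stmt}

\begin{proof}
Play $\omega$ rounds with $J=H_0$. Before round $n$ we shall have trees $T_\sigma$, for $\sigma\in2^n$, such that $(T_\sigma,p^n)$ is a condition extending $\bp_\sigma$.

For each $\sigma\in2^n$, BAD chooses a pair $(\bp_{\sigma0},\bp_{\sigma1})\in E_{a_n}$ of extensions of $(T_\sigma,p^n)$. By passing to restrictions, he makes their stems incomparable. For $\sigma\in2^{n+1}$, let $U_\sigma$ be the tree of $\bp_\sigma$. The stems of these trees are pairwise incomparable. BAD glues the systems of the $\bp_\sigma$ on their stems, with $p^n$ elsewhere. He plays the result as $q^n$, together with $m_n=\bigcup_\sigma U_\sigma$. Each $(U_\sigma,q^n)$ is a condition extending $\bp_\sigma$. After GOOD's reply, (3.4) and (4.6) give the trees $T_\sigma\subseteq U_\sigma$.

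The tree $T=\bigcap_nm_n$ consists of the initial segments of the stems, so it is perfect. For every $n$, each $x\in[T]$ is a branch of some $T_\sigma$ with $\sigma\in2^n$, and so follows $p^n_{H_0}[x]$. By (4.6), it follows $p^\omega_{H_0}[x]$ with final tree $T$. Thus $\bq=(T,p^\omega)$ is a condition extending $\bp$.

Given an extension of $\bq$, restrict it to a node above the stem of some $\bp_\sigma$ with $\sigma\in2^{n+1}$. The restriction extends $(U_\sigma,q^n)$, and hence $\bp_\sigma$.
\end{proof}

\begin{stmt}{(5.2) Lemma}
Let $D$ be an open dense class, $(T,p)$ a condition, and $J=A^+\le\tp(p)$. There are $p'$ with $p\le_Jp'$, and $d\subseteq D$ with $|d|\le|J|$, such that $d$ is predense above $(T,p')$.
\end{stmt}

\begin{proof}
The \emph{lower part} of an extension $(U,q)$ of $(T,p)$ is
\[
(U,\langle q_B:B\le A\rangle,\langle z^q_B:B<A\rangle).
\]
It is a member of $J$. Enumerate $J$ as $\langle w_\xi:\xi<|J|\rangle$, and play $|J|$ rounds. In these rounds $J_\xi=J$, so the bottom pattern is unchanged and each $(T,p^\xi)$ is a condition.

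If some $(U,q)\in D$ extends $(T,p^\xi)$ and has lower part $w_\xi$, BAD chooses one and puts it into $d$. He glues $q$ on the stem of $U$ with $p^\xi$ elsewhere, mixes the result with $p^\xi$ at $J$, and plays this as $q^\xi$. If there is none, he plays $q^\xi=p^\xi$. Let $p'=p^{|J|}$.

Let $(U,q')\in D$ extend $(T,p')$, and let $w_\xi$ be its lower part. It extends $(T,p^\xi)$, so some $(U,q)$ with the same lower part was chosen in round $\xi$. On the stem of $U$ and at levels $\ge J$, $q^\xi$ has the strings of $q$ and at least its promises, and $q'$ extends $q^\xi$. Below $J$, the systems $q$ and $q'$ differ at most in their promises at $A$. So adding $z^q_A$ to $z^{q'}_A$ gives a common extension of $(U,q)$ and $(U,q')$.
\end{proof}

Let $\beta(\xi)$ denote the least uncountable beth number greater than $\xi$.

\begin{stmt}{(5.3) Lemma}
Let $\bp\in\bP$, let $\mu$ be an infinite cardinal, and let $\langle D_a:a\in I\rangle$ be a definable family of open dense classes. There is a function in $V$ which assigns to each sequence $\langle a_\zeta:\zeta\le\xi\rangle$ from $I$, with $\xi<\mu$, a subset of $D_{a_\xi}$ of size at most $\beta(\xi)$, and which has the following property. For every sequence from $I$ of limit length at most $\mu$, there is $\bq\ge\bp$ above which all the sets assigned to its initial segments are predense.
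\end{stmt}

\begin{proof}
Let $\bp=(T,p)$. Pad $p$ so that its top has size at least $\beta(\mu)$, and play with $J=H_1$. Then $|J_\xi|=\beta(\xi)$. In round $\xi$, BAD applies (5.2) to $D_{a_\xi}$, $(T,p^\xi)$ and $J_\xi$. He plays the resulting system, and we assign the resulting set $d$. For a sequence of length $j$, take $\bq=(T,p^j)$.
\end{proof}

\itm{5.4}{PRETAMENESS AND COVERING.}

A class forcing is \emph{pretame} if, for every definable set-indexed family $\langle D_a:a\in I\rangle$ of dense classes, every condition has an extension $\bq$ for which there is a sequence $\langle d_a:a\in I\rangle\in V$ of sets $d_a\subseteq D_a$ predense above $\bq$. We use the theorem, due to M.~Stanley and Friedman, that a pretame forcing satisfies the forcing theorem and that $(V[G],\in,V,\Omega,G)\models\mathrm{ZFC}^-$; see \cite[Chapter 2]{Fbook} and \cite{HKS}.

Apply (5.3) to an enumeration of $I$ and the upward closures of the $D_a$, and replace each condition obtained by a weaker member of $D_a$. This shows that $\bP$ is pretame.

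Let $\dot f$ name a function from $\omega$ to $V$. Apply (5.1) with $a_n=n$, where $E_n$ is the class of pairs of conditions which both decide $\dot f(n)$. By density, this proves Theorem 1(2).

In the same way, (5.3) shows for $\iota>0$ that the range of a function from $\beth_\iota^V$ to $V$ is included in a set of size $\beth_\iota$ in $V$. With the case $\iota=0$ just proved, this is the first assertion of Theorem 1(4). In particular, every $(\beth_\iota^+)^V$ remains a cardinal.

\section*{\S 6. DECODING}

Let $G$ be generic, and let $r$ be the union of the stems of its conditions. By density of suitable restrictions, $r\in2^\omega\setminus V$. Also $r\in[T]$ for all $(T,p)\in G$. For each level $A$ put
\[
\Gamma_A=\bigcup\{p_A[r]:(T,p)\in G,\ A\le\tp(p)\}.
\]
This is a string on $A$. The notions of \S1 are now taken at $x=r$.

By (3.3), (3.4) and density, the following holds.
\begin{itemize}
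\item[$(*)$] Given $a\in V$, a level $A$ and a condition in $G$, there are a stronger $(T,q)\in G$ with $\tp(q)>A$, a structure $\N=(\Theta,\in,\lhd,q,a)$ as in (3.3), and a tree $T'$, such that $(T',q^*(\N,H_0))\in G$.
\end{itemize}

\begin{stmt}{(6.1) Lemma}
Each $\Gamma_A$ has length $(|A|^+)^V$, and the union of the scopes of its entries is $A^+$. Its limit entries are justified by certified pairs. The real $r$ follows $\Gamma_{H_0}$, and every other $\Gamma_A$ is read from below.
\end{stmt}

\begin{proof}
By $(*)$ with $a=(A,w)$, each $w\in A^+$ belongs to the scopes of cofinally many entries. Each scope has size at most $|A|$, and so does each proper initial segment of $\Gamma_A$. Since $(|A|^+)^V\subseteq A^+$ remains a cardinal, the length is as stated.

The assertions about limit entries, about $H_0$ and about limit levels follow from (C), (2.3) and (B), respectively.

Let $v$ immediately follow $u$ in $\Gamma_{A^+}$. By $(*)$ with $a=(A,u,v)$, some condition in $G$ has these two entries at $r$ and has $u,v$ among its promises at $A$. So every sufficiently late entry $y$ of $\Gamma_A$ which answers $u$ does so with $v\cap\scp(y)$. By $(*)$ with $a=(A,u,v,w)$, for each $w\in A^+$ cofinally many entries answer $u$ and have $w$ in their scope. Hence $\nx_{A^+}(u)=v$.
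\end{proof}

It follows that $|A^+|=|A|^+$ in $V[G]$. By induction, $|H_\iota|=\aleph_\iota$ in $V[G]$, and $\aleph_{\iota+1}^{V[G]}=(\beth_\iota^+)^V$. This completes Theorem 1(4).

Let $N$ be the $L[r]$ of $V[G]$. It satisfies ZFC$^-$ and has arbitrarily large cardinals. By G\"odel's condensation argument, it satisfies ZFC + GCH.

\begin{stmt}{(6.2) Lemma}
$V\subseteq N$, and $V$, $\Omega$ and $A\mapsto\Gamma_A$ are definable from $r$ in $N$.
\end{stmt}

\begin{proof}
Carry out the following recursion in $N$. Given a level $A$ and the strings below it, generate entries for as long as possible. The first is $\emptyset$ or the seal. Successor entries are given by $\nx_A$; at $H_0$, the entry with index $\eta+1$ is instead the unique $y$ such that $r$ is a branch of some $S_\eta[y,m]$. A limit entry is the one justified by a certified pair. Keep the first $(|A|^+)^N$ entries, and take the union of their scopes as the next level. Take unions of levels at limits.

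Suppose that the recursion has reached the true level $A$, with the strings $\Gamma_B$ below it. By (6.1) and (1.5), the first $(|A|^+)^V$ entries generated are those of $\Gamma_A$. So $\Gamma_A\in N$, and therefore $A^+\in N$. Since $A^+$ contains a map of $A$ onto each nonzero ordinal below $(|A|^+)^V$, we get $(|A|^+)^N=(|A|^+)^V$. Thus the recursion keeps exactly $\Gamma_A$ and finds the true $A^+$.

Now $V$ is the union of the levels, and $\Omega$ can be read from the markers.
\end{proof}

\begin{stmt}{(6.3) Lemma}
$G$ is definable from $r$ in $N$. Hence $V[G]=N$.
\end{stmt}

\begin{proof}
\emph{Near $r$} means on some $t\subset r$. Call a system $q\in V$ \emph{visible} if there is a structure $\N=(\Theta,\in,\lhd,q,a)\in V$, as in (3.3), such that $\Th(\N)\cap A$ is an entry of $\Gamma_A$ for all $A\le\tp(q)$. By (6.2) these notions are definable in $N$. We need two facts.
\begin{itemize}
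\item[(i)] The system of each condition in $G$ is lengthened near $r$ by a visible system.
\item[(ii)] Each visible system is lengthened near $r$ by the system of a condition in $G$.
\end{itemize}

Fact (i) follows from $(*)$. For (ii), let $\tau=\Th(\N)$ witness that $q$ is visible, and let $A\le\tp(q)$. Choose $(T,p)\in G$ and $t\subset r$ with $(\tau\cap A,\tau\cap A,t)\in p_A$. Then, always on $t$, $\tau\cap B$ is an entry of $p_B[x]$ for $B=A$. If $A$ is a limit, (B)(2) gives this for all $B$ in some interval $(A',A]$. By (D) and (3.3)(1), for these $B$ and always on $t$, $q_B[x]$ is an initial segment of $p_B[x]$. Working down from $\tp(q)$, we cover all levels by finitely many such points and intervals. A common extension in $G$ of the corresponding conditions proves (ii).

We claim that a condition $(T,p)$ belongs to $G$ iff
\begin{quote}
$r\in[T]$, some visible system lengthens $p$ near $r$, and every such system keeps the promises of $p$ near $r$.
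\end{quote}

Let $(T,p)\in G$. The first requirement is clear, and the second is (i). If $q$ is visible and lengthens $p$ near $r$, then by (ii) some extension of $(T,p)$ in $G$ lengthens $q$ near $r$. This extension keeps the promises of $p$ near $r$, and therefore so does $q$.

Conversely, assume the three requirements. Choose $(T',p')\in G$ which either extends $(T,p)$ or is incompatible with it. By (ii), we may assume that $p'$ lengthens $p$ near $r$. The conditions whose tree is included in $T$, or whose stem is outside $T$, are dense. Since $r\in[T]$, we may also assume that $T'\subseteq T$. By (i), some visible system lengthens $p'$ near $r$. That system keeps the promises of $p$ near $r$, so $p'$ lengthens $p$ and keeps its promises on some $t\subset r$. Restrict $T'$ to $t$, and add the promises of $p$ to those of $p'$. The result extends both conditions. Hence $(T',p')$ extends $(T,p)$, and $(T,p)\in G$.

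Every name in $V$ can now be evaluated in $N$, so $V[G]=N$.
\end{proof}

\section*{\S 7. MINIMALITY AND STATIONARY SETS}

\itm{7.1}{MINIMALITY.}

Let $\bp$ force that $\dot Z$ is a subset of $V$ which does not belong to $V$. Let $E$ be the class of pairs of conditions which decide ``$w\in\dot Z$'' in opposite ways, for some $w\in V$. Every extension of $\bp$ has a pair of extensions in $E$, since otherwise it would force $\dot Z\in V$.

Apply (5.1) with this single class. Choose $w_\sigma$ on which $\bp_{\sigma0}$ and $\bp_{\sigma1}$ disagree, and let $a=\{w_\sigma:\sigma\in2^{<\omega}\}$. Suppose that $\bq\in G$. For each $n$, exactly one $\bp_\sigma$ with $\sigma\in2^n$ lies in $G$, and these $\sigma$ form a branch. At a node $\sigma$ of this branch, the truth value of $w_\sigma\in Z$ determines the next node. The union of the stems along the branch is $r$. By density, this proves the first assertion of Theorem 1(1).

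If $V\subsetneq N'\subseteq L[r]$ and $N'$ is a transitive model of ZF, take $Z\in N'\setminus V$ of least rank. Then $Z\subseteq V$, so $r\in N'$ and $N'=L[r]$.

\itm{7.2}{PROPERNESS.}

Let $S\subseteq[I]^\omega$ be stationary in $V$, and let $\bp$ force $\dot f:I^{<\omega}\to I$. Apply (5.1) with the index set $I^{<\omega}$, where $E_a$ is the class of pairs of conditions which both decide $\dot f(a)$. To each $\langle a_0,\dots,a_n\rangle$ this associates the finite set of values given to $\dot f(a_n)$ by the $\bp_\sigma$ with $\sigma\in2^{n+1}$.

Choose $b\in S$ which includes this finite set whenever $a_0,\dots,a_n\in b^{<\omega}$. Let $\langle a_n:n<\omega\rangle$ enumerate $b^{<\omega}$. The corresponding $\bq$ forces that $b$ is closed under $\dot f$. This proves Theorem 1(3).

\itm{7.3}{THE CASE OF GCH.}

Assume GCH in $V$. Every infinite cardinal is then a beth number, so cofinalities are preserved by Theorem 1(4).

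Let $\kappa$ be regular and uncountable, and enumerate its bounded subsets as $\langle b_\alpha:\alpha<\kappa\rangle$. A limit ordinal $\gamma<\kappa$ is \emph{approachable} if it has a cofinal subset of order type $\operatorname{cf}\gamma$ all of whose proper initial segments are enumerated before $\gamma$. This notion is due to Shelah \cite{Sh}. Modulo clubs it does not depend on the enumeration. Club many points are approachable if $\kappa$ is inaccessible, if $\kappa$ is the successor of a regular cardinal, or if $\kappa=\lambda^+$ and $\square_\lambda$ holds; see \cite{Ei}.

Let $S\subseteq\kappa$ be a stationary set of approachable points. By (7.2) we may assume that $\kappa>\omega_1$. Let $\bp$ force that $\dot C$ is a club of $\kappa$. Apply (5.3) with $\mu=\kappa$ to the classes $D_\alpha$ of conditions which decide $\min(\dot C\setminus\alpha)$ or are incompatible with $\bp$.

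Suppose that $b\subseteq\kappa$ has order type $\xi+1$, where $\beta(\xi)<\kappa$. Its increasing enumeration is assigned fewer than $\kappa$ conditions. Let $g(b)<\kappa$ bound the values in $\kappa$ which they give to $\min(\dot C\setminus\max b)$. Choose $\gamma\in S$ closed under the partial function $\alpha\mapsto g(b_\alpha)$, and let $b$ witness that $\gamma$ is approachable. For $\xi<\operatorname{cf}\gamma$ we have $\beta(\xi)\le\max(\omega_1,\operatorname{cf}\gamma)<\kappa$. So the condition $\bq$ given by the increasing enumeration of $b$ forces that $\dot C$ is unbounded in $\gamma$, and hence that $\gamma\in\dot C$. This completes the proof of Theorem 1. \qed

\itm{7.4}{THE LIMITS OF PRESERVATION.}

In any model of ZFC + GCH which includes $V$ and has the same ordinals, induction gives $|\beth_\iota^V|\le\aleph_\iota$. Hence $\aleph_{\iota+1}\ge(\beth_\iota^+)^V$ there, and the alephs in Theorem 1(4) are the least possible.

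The exception in Theorem 1(5) cannot be dropped, whatever forcing is used. The argument is a form of Shelah's proof that approachability fails above a supercompact cardinal \cite{Sh,Ei}.

\begin{stmt}{Proposition}
In $V$, let $\kappa$ be $\lambda^+$-supercompact, where $\lambda=\kappa^{+\omega}$. There is a stationary $S\subseteq\lambda^+$ which is nonstationary in every model $L[r]\supseteq V$ of ZFC, with $r$ a real, that has the same ordinals and cofinalities as $V$.
\end{stmt}

\begin{proof}
In $V$, fix functions $f_\alpha:\omega\to\lambda$, for $\alpha<\lambda^+$, increasing under eventual domination $<^*$. Let $S$ be the set of $\gamma<\lambda^+$ of uncountable cofinality which have a cofinal subset $Z$ such that
\[
|\{f_\alpha(n):\alpha\in Z,\ n<\omega\}|<\operatorname{cf}\gamma .
\]
Let $j$ be a $\lambda^+$-supercompactness embedding. Then $\sup j[\lambda^+]$ belongs to $j(S)$, as witnessed by $j[\lambda^+]$, and it belongs to $j(C)$ for every club $C\subseteq\lambda^+$. So $S$ is stationary.

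Now work in $L[r]$, where GCH and $\square_\lambda$ hold. Since $\lambda^+>2^{\aleph_0}$, the sequence has an exact upper bound $g$ \cite[Lemma 24.10]{Je}. That is, $f_\alpha<^*g$ for all $\alpha$, and every $h<^*g$ is eventually below some $f_\alpha$. For each $\rho<\lambda$ we have $\operatorname{cf}g(n)>\rho$ for almost all $n$. Otherwise fewer than $\lambda$ functions would be cofinal below $g$ on an infinite set of coordinates, and a single $f_\alpha$ would dominate them all there.

Given $b\subseteq\lambda^+$ of order type less than $\lambda$, define by recursion
\[
h_\xi(n)=\sup\{f_{\alpha_\zeta}(n):\zeta<\xi,\ f_{\alpha_\zeta}(n)<g(n)\}.
\]
Here $\alpha_\xi$ is the least ordinal, above the earlier $\alpha_\zeta$ and the $\xi$th member of $b$, such that $h_\xi<^*f_{\alpha_\xi}$. It exists because $h_\xi<^*g$, and it depends only on the first $\xi+1$ members of $b$. Club many points are approachable, so for club many $\gamma$ there is such a sequence $\langle\alpha_\xi:\xi<\operatorname{cf}\gamma\rangle$ cofinal in $\gamma$.

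Let $\gamma$ be one of these points, with $\operatorname{cf}\gamma>\omega$, and let $Z$ be cofinal in $\gamma$. For each $\xi$ choose $\nu_\xi\in Z$ and $\xi'$ with $\alpha_\xi<\nu_\xi<\alpha_{\xi'}$. Then choose $n$ with
\[
h_\xi(n)<f_{\nu_\xi}(n)<f_{\alpha_{\xi'}}(n)<g(n).
\]
One $n$ serves for cofinally many $\xi$. If $\zeta$ and $\xi$ are two of these and $\zeta'<\xi$, then $f_{\nu_\zeta}(n)<f_{\alpha_{\zeta'}}(n)\le h_\xi(n)<f_{\nu_\xi}(n)$. So the functions indexed by $Z$ take at least $\operatorname{cf}\gamma$ values, and $\gamma\notin S$.
\end{proof}

\end{document}
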